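\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
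\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Pic}{Pic}

\title[Mirror symmetry for log Calabi--Yau orbifolds and the $K$-order]{Homological mirror symmetry for all log Calabi--Yau orbifold surfaces, and Lefschetz stabilization as the mirror of the $K$-order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove homological mirror symmetry for every projective orbifold surface with a singular nodal anticanonical divisor, with no restriction on the stabilizers or on the complex structure. The mirror is a Lefschetz stabilization of the Hacking--Keating fibration, with a B-field given by the period point. More generally, for two compactifications of the same open surface, stabilization of the mirror corresponds exactly to an inequality between the canonical divisors. We also show that no other orbifold of dimension at least two is mirror to an exact Lefschetz fibration on a four-manifold, and we classify the mirrors in terms of anticanonical divisors and full exceptional collections.
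\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\subsection{Main results}
An \emph{orbifold} will be a connected, smooth, proper Deligne--Mumford stack over $\C$ with projective coarse space and trivial generic stabilizer. A \emph{log Calabi--Yau orbifold surface} is a pair $(\cX,\cD)$, where $\cX$ is a two-dimensional orbifold and $\iota:\cD\hookrightarrow\cX$ is a reduced nodal anticanonical divisor with at least one node.

Simeonov \cite[Theorem 0.1]{Sim} proved homological mirror symmetry for such pairs under two assumptions. The orbifold points must be isolated, cyclic and located at nodes of $\cD$, and the minimal resolution must have the distinguished complex structure. We remove both assumptions. Thus $\cX$ may have stabilizers along whole components of $\cD$, noncyclic stabilizers at the nodes, and nonabelian stabilizers in the interior $\cU=\cX\setminus\cD$.

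On the symplectic side we use graded exact Lefschetz fibrations $w:W\to\C$ on four-manifolds, together with a B-field $b\in H^2(W;\C^\times)$. The Fukaya--Seidel category $\cF(W,w;b)$ has a functor $\cap$ to the wrapped Fukaya category $\cW(\Sigma)$ of the fiber, which sends a thimble to its vanishing cycle (Definition \ref{def:FS}). A \emph{mirror of} $(\cX,\cD)$ is a triple $(W,w,b)$ together with $A_\infty$ equivalences
\[D^b(\cX)\simeq\cF(W,w;b),\qquad D^b(\cD)\simeq\cW(\Sigma)\]
which intertwine $\iota^*$ and $\cap$.

\begin{thm}[Homological mirror symmetry]\label{thm:main}
Let $(\cX,\cD)$ be any log Calabi--Yau orbifold surface, and let $(Y,D)$ be the minimal resolution of its coarse space. Let $w_Y:W\to\C$ be the Hacking--Keating fibration. Let $b\in H^2(W;\C^\times)$ be the class given by the period point of $(Y,D)$, for a suitable orientation of $D$ (Section \ref{sec:map}). There is an exact Lefschetz fibration $w_\cX$ with the following properties.
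\begin{itemize}
\item It is obtained from $w_Y$ by Lefschetz stabilizations, so its total space is $W$.
\item The triple $(W,w_\cX,b)$ is a mirror of $(\cX,\cD)$, and there is a commutative diagram
\[\begin{tikzcd}
D^b(Y)\arrow[r,"\simeq"]\arrow[d,hook,"\Phi"']&\cF(W,w_Y;b)\arrow[d,hook]\\
D^b(\cX)\arrow[r,"\simeq"]&\cF(W,w_\cX;b).
\end{tikzcd}\]
Here $\Phi$ is the McKay-type embedding of Corollary \ref{cor:chain}, and the right-hand arrow is induced by stabilization.
\item The fibration $w_\cX$ stays the same when $(Y,D)$ is deformed to the distinguished pair as in Section \ref{sec:map}, keeping the orbifold structure along the boundary. For that pair, $b$ is trivial.
\end{itemize}
\end{thm}

The first bullet is a case of a general correspondence. Two pairs with the same interior can be compared in Kawamata's $K$-order: we write $K_{\cX'}\le K_\cX$ if the divisors of one rational $2$-form on $\cX'$ and $\cX$ satisfy this inequality after pullback to a common resolution.

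\begin{thm}[Stabilization is mirror to the $K$-order]\label{thm:K}
Let $(\cX',\cD')$ and $(\cX,\cD)$ be log Calabi--Yau orbifold surfaces with the same interior $\cU$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $K_{\cX'}\le K_\cX$.
\item There are mirrors $(W,w',b)$ of $(\cX',\cD')$ and $(W,w,b)$ of $(\cX,\cD)$ such that $w$ is obtained from $w'$ by stabilizations, and the induced embedding $D^b(\cX')\hookrightarrow D^b(\cX)$ commutes with restriction to $\cU$.
\end{enumerate}
In (b), the thimbles of $w'$ can be made to correspond to any given full exceptional collection on $\cX'$. If $K_{\cX'}=K_\cX$, then $w=w'$.
\end{thm}

Our last theorem shows that the class of orbifolds in Theorem \ref{thm:main} cannot be enlarged, and it describes all of their mirrors.

\begin{thm}[Classification]\label{thm:class}
Let $\cX$ be an orbifold of dimension at least two. The following are equivalent.
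\begin{enumerate}[label=(\alph*)]
\item There is an $A_\infty$ equivalence $D^b(\cX)\simeq\cF(W,w;b)$, for some graded exact Lefschetz fibration on a four-manifold and some B-field.
\item There is a divisor $\cD$ such that $(\cX,\cD)$ is a log Calabi--Yau orbifold surface.
\end{enumerate}
Given an equivalence as in (a), shrink the fiber to the subsurface filled by the vanishing cycles. The result is a mirror of $(\cX,\cD)$, with the given equivalence, for a unique $\cD$. Its Lefschetz fibration is determined by $\cD$ and by the full exceptional collection which corresponds to the thimbles. Every $\cD$ as in (b) occurs with every full exceptional collection.
\end{thm}

Theorem \ref{thm:class} makes no claim about fibrations with closed fibers or with total space of higher dimension. We also leave open whether different full exceptional collections always give Hurwitz equivalent fibrations.

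\subsection{Mirror symmetry for log Calabi--Yau surfaces}
Auroux, Katzarkov and Orlov treated weighted projective planes and del Pezzo surfaces, matching deformations with B-fields and non-exact symplectic forms \cite{AKO1,AKO2}. Ueda and Yamazaki treated toric orbifolds of toric del Pezzo surfaces \cite{UY}. Hacking and Keating \cite{HK} proved homological mirror symmetry for all smooth pairs with the distinguished complex structure. They showed that corner blow-ups are mirror to stabilizations, and they explained why the period point should be mirror to the complexified symplectic class. Other approaches to the open surface appear in \cite{Var,Pas}.

The closest work is \cite{Sim}, where the special McKay correspondence of Ishii and Ueda \cite{IU} is shown to be mirror to stabilization. That paper also treats other complex structures for the family $X_{k+1}\subset\mathbb P(1,1,1,k)$. The stabilizations of \cite{HK} come from extracting boundary curves, while those of \cite{Sim} come from contracting them. Theorem \ref{thm:K} accounts for both, since neither operation decreases the canonical divisor.

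\subsection{The construction of the mirror}
As in \cite{HK,Sim}, we restrict a full exceptional collection to $\cD$ and apply mirror symmetry for nodal stacky curves \cite{LP2,Hab}. We do not compute the resulting objects. They are spherical, so the classification of \cite{HKK} forces them to be simple closed curves with rank one local systems; compare \cite{AS,Opp1}. The curves are the vanishing cycles, and the local systems give the B-field.

The main work is to reverse this construction. Seidel's description of the fiber as a noncommutative anticanonical divisor \cite{Sei2,Sei3} produces $\cD$ from the fibration. An estimate on phase functions then recovers the whole wrapped category of the fiber from the vanishing cycles. This step is in the spirit of the Koszul duality results of \cite{BGO}. Finally, the wrapped category determines the surface, as in \cite{Opp2}.

\subsection{Lefschetz stabilization}
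A \emph{stabilization} attaches a $1$-handle to the fiber and puts a new vanishing cycle, which meets the cocore once, at the front of the list. It does not change the Weinstein deformation class of the total space \cite{GP}.

We use Simeonov's idea that an exceptional sheaf pushed forward from $\cD$ gives an arc along which one can destabilize. Our classification then identifies the destabilized fibration from its Fukaya--Seidel category. This replaces the explicit computations of \cite{Sim}, and it works for any two comparable compactifications.

\subsubsection{Example}
Let $D\subset\mathbb P^2$ be a nodal cubic, and let $\cX_r$ be obtained by taking $r$-th roots of the local branches of $D$. The stabilizer is $\mu_r$ along the boundary and $\mu_r\times\mu_r$ at the node. The mirror has $r^2+2$ critical points, and its fiber has Euler characteristic $-r^2$. It is a stabilization of the mirror of $\cX_{r'}$ for every $r'<r$. The birational map $\cX_r\dashrightarrow\cX_{r'}$, on the other hand, is a morphism only when $r'$ divides $r$.

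\subsection{Organization of the paper}
Section \ref{sec:A} collects the facts we need about Fukaya categories of surfaces. Section \ref{sec:B} factors a $K$-inequality into elementary moves. Section \ref{sec:class} constructs the mirror and proves Theorem \ref{thm:class}. Section \ref{sec:stab} proves Theorems \ref{thm:K} and \ref{thm:main}. Two arguments about curves on surfaces are placed in the Appendix. All categories and functors are $\C$-linear and $A_\infty$, and functors between categories of sheaves are derived.

\section{Fukaya categories of surfaces and of Lefschetz fibrations}\label{sec:A}

\subsection{Curves and morphisms}
A \emph{graded surface} is a compact connected oriented surface $\Sigma$ with nonempty boundary and a line field. We assume that $\chi(\Sigma)<0$. This loses nothing, because attaching $1$-handles does not affect the Floer theory of closed curves.

Give the interior a complete hyperbolic metric of finite area, so that the boundary components become cusps. In each cusp $\{y\gg0\}/(x\sim x+1)$, we take the angle of the line field to be a linear function of $x$. An \emph{arc} is a complete geodesic with both ends in cusps. A \emph{closed curve} is a primitive closed geodesic or a simple loop around a cusp; the latter is called \emph{peripheral}. A grading of a curve is a phase function $\alpha$, that is, a continuous real lift of its angle with the line field, divided by $\pi$.

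Let $\cW(\Sigma)$ be the triangulated envelope of the wrapped Fukaya category. It agrees with the topological Fukaya category of \cite{HKK}; see Abouzaid's appendix to \cite{Boc}. We use the following standard description.

\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item The category is homologically smooth and is generated by arcs. Every object is a finite direct sum of indecomposables. These are the graded arcs and the graded closed curves with an indecomposable local system \cite[Theorem 4.3]{HKK}.

\item Let $(\gamma,\xi)$ and $(\gamma',\xi')$ be indecomposable, with phases $\alpha$ and $\alpha'$. Since geodesics bound no bigons, their graded morphism space is the direct sum of the following pieces (see \cite{OPS} for an algebraic treatment).
\begin{itemize}
\item Each transverse crossing gives $\Hom(\xi,\xi')$ in degree $\lfloor\alpha'-\alpha\rfloor+1$. If $\gamma=\gamma'$, each self-crossing counts twice.
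\item If $\gamma=\gamma'$, there is a shift of the cohomology of the domain of $\gamma$ with coefficients in $\Hom(\xi,\xi')$.
\item An end of $\gamma$ and an end of $\gamma'$ in the same cusp $c$ give an infinite sequence of boundary chords. The shortest has degree $\alpha'-\alpha+O(1)$, with the phases taken at these ends and the bound depending only on $\Sigma$. Each further turn adds an integer $\nu_c$ to the degree. Up to a universal sign, $\nu_c$ is the winding number of the boundary component.
\end{itemize}
The generators between arcs are indexed by pairs of lifts to the hyperbolic plane whose closures meet, modulo $\pi_1(\Sigma)$. Composition respects lifts. For disjoint embedded arcs, chords compose by concatenation.

\item Let $V_1,\dots,V_m$ be graded simple closed geodesics with local systems, whose union is connected and contains a crossing. The \emph{subsurface filled by them}, $N$, is a regular neighbourhood of the union together with the complementary discs. It is $\pi_1$-injective. The full $A_\infty$ subcategory on the $V_j$ is the same in $\cW(N)$ as in $\cW(\Sigma)$, since all generators and polygons lift to the cover of $\Sigma$ with fundamental group $\pi_1(N)$. In a cusped metric on $N$, the $V_j$ cut $N$ into polygons and once-punctured polygons.
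\end{enumerate}

\begin{rem}\label{rem:split}
The finite sums of closed curves form a split-closed triangulated subcategory. Indeed, they form the same subcategory in a partially wrapped category with enough stops to have a full exceptional collection, and such a category is split-closed.

If no $\nu_c$ vanishes, all of $\cW(\Sigma)$ is split-closed. For then $\End^0$ of an arc is a finite-dimensional algebra, graded by the torsion-free group $\pi_1(\Sigma)$, with neutral component $\C$. Such an algebra is local, so $\cW(\Sigma)$ is a Krull--Schmidt category.
\end{rem}

\subsection{Spherical objects}
An object is \emph{spherical} if its graded endomorphism space is $H^*(S^1;\C)$. Simple closed curves will always carry the nontrivial spin structure.

\begin{lemma}\label{lem:sph}
A spherical object of $\cW(\Sigma)$ is a homologically nontrivial simple closed curve with a local system of rank one.
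\end{lemma}
\begin{proof}
The object is indecomposable. It is not an arc, because arcs have infinite-dimensional endomorphism algebras. By (W2), a closed curve with $k$ self-crossings and an indecomposable local system of rank $r$ has an endomorphism algebra of dimension $2r+2kr^2$. Hence $r=1$ and $k=0$.

A nullhomologous simple closed curve bounds a subsurface of odd Euler characteristic. By the Poincar\'e--Hopf theorem its winding number is nonzero, so it has no grading.
\end{proof}

\begin{lemma}\label{lem:family}
Let $C$ be a projective scheme or a closed substack of an orbifold, and let $\Theta:\Perf(C)\to\cW(\Sigma)$ be a functor. Let $T$ be a smooth connected algebraic curve, and let $F\in\Perf(C\times T)$ be such that $\Theta F_t$ is spherical for every $t$. Then the curve underlying $\Theta F_t$ is independent of $t$, and the holonomy of the local system is a morphism $T\to\Gm$.
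\end{lemma}
\begin{proof}
Let $\gamma_t$ be the curve underlying $\Theta F_t$. Fix $t_0$ and put $\gamma=\gamma_{t_0}$. The Floer complex from $\gamma$, equipped with the universal rank one local system, is a functor $\cW(\Sigma)\to\Perf(\Gm)$. Compose it with $\Theta$ and tensor with $\Perf(T)$, using \cite{BFN}. This sends $F$ to a perfect complex $M$ on $\Gm\times T$ whose fiber at $(\eta,t)$ computes $\Hom^*((\gamma,\eta),\Theta F_t)$.

Let $S$ be the support of $M$. By (W2), its fiber over $t$ is all of $\Gm$ if $\gamma_t$ crosses $\gamma$, is one point if $\gamma_t=\gamma$, and is empty otherwise. Near a point of the second kind, $M$ has the form $\cO\to\cO$. So $S$ is a curve there, not contained in the fiber.

Apply this at $t_0$. We see that $S$ is a proper closed subset which dominates $T$, so $\gamma_t=\gamma_{t_0}$ for all but finitely many $t$. As $t_0$ was arbitrary, $\gamma_t$ is constant. Now $S$ is a curve mapping bijectively to the smooth curve $T$. It is therefore the graph of a morphism.
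\end{proof}

The next statement is a form of Opper's geometrization theorem \cite{Opp2}. We prove the version we need in the Appendix.

\begin{prop}\label{prop:geom}
Let $\Sigma$ and $\Sigma'$ be graded surfaces with all $\nu_c>0$, and let $\Xi:\cW(\Sigma)\to\cW(\Sigma')$ be an equivalence. There is an orientation-preserving diffeomorphism $\Sigma\to\Sigma'$ which, for every spherical object $Z$, takes the curve underlying $Z$ to the curve underlying $\Xi Z$, up to isotopy.
\end{prop}

\subsection{Lefschetz fibrations and B-fields}
Up to deformation, an exact Lefschetz fibration $w:W\to\C$ on a connected four-manifold, with a basis of vanishing paths, is given by its fiber $\Sigma$ and a sequence $V_1,\dots,V_m$ of homologically nontrivial simple closed curves, up to isotopy \cite{Sei1,GP}. It is \emph{graded} if $\Sigma$ has a line field and the $V_j$ have gradings.

Up to homotopy, $W$ is $\Sigma$ with a disc attached along each $V_j$. So there is an exact sequence
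\[H^1(\Sigma;\C^\times)\longrightarrow\prod_jH^1(V_j;\C^\times)\longrightarrow H^2(W;\C^\times)\longrightarrow1 .\]

\begin{defn}\label{def:FS}
Lift $b\in H^2(W;\C^\times)$ to rank one local systems $\xi_j$ on the $V_j$. Let $\cB\subset\cW(\Sigma)$ be a strictly unital model of the full subcategory on the objects $(V_j,\xi_j)$. Let $\cA\subset\cB$ be the directed subcategory, which keeps the identities and the morphisms from $V_i$ to $V_j$ for $i<j$. We put $\cF(W,w;b)=\mathrm{Tw}\,\cA$, and we write $\cap:\cF(W,w;b)\to\cW(\Sigma)$ for the functor induced by the inclusion.
\end{defn}

Two lifts of $b$ differ by a local system on $\Sigma$, so they give equivalent categories. This is the prescription of \cite{AKO1,AKO2} for a complex B-field which vanishes along the reference fiber. For trivial $b$ it is the usual Fukaya--Seidel category.

\section{The derived category of a log Calabi--Yau orbifold surface}\label{sec:B}

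\subsection{The local structure}
Let $(\cX,\cD)$ be a log Calabi--Yau orbifold surface, and let $\Omega$ be a rational $2$-form with divisor $-\cD$. Let $Y\to X$ be the minimal resolution of the coarse space, and let $D\subset Y$ be the reduced preimage of the boundary.

\begin{lemma}\label{lem:local}
The stabilizer of a point of $\cU$ is a subgroup of $SL_2(\C)$. At a smooth point of $\cD$ it is a cyclic group of reflections fixing $\cD$. At a node $q$ it is a diagonal group $G_q$ preserving both branches. The surface $Y$ is rational, and $D$ is an anticanonical cycle of rational curves, possibly irreducible.
\end{lemma}
\begin{proof}
The stabilizer acts faithfully on a chart and preserves $\Omega$. This proves the first claim. At a smooth point of $\cD$ it preserves the nowhere vanishing residue of $\Omega$, so it acts trivially on $\cD$. At a node, exchanging the branches would change the sign of the iterated residue.

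Thus $X$ has Du Val singularities in the interior and is toroidal along the boundary. Consequently $\Omega$ has divisor $-D$ on $Y$, and $D$ is nodal and singular. By adjunction, a singular connected component of $D$ is a cycle of rational curves. The surface $Y$ has negative Kodaira dimension, and such a cycle cannot lie in a fiber of a ruling. Hence $Y$ is rational. Finally, $D$ is connected because $H^1(Y,K_Y)=0$.
\end{proof}

Put $U=Y\setminus D$. This is the minimal resolution of the coarse space of $\cU$.

\begin{lemma}\label{lem:count}
A full exceptional collection on $\cX$ has length $\chi(U)+\sum_q|G_q|$.
\end{lemma}
\begin{proof}
The length is the Euler characteristic of Hochschild homology. By the orbifold Hochschild--Kostant--Rosenberg theorem (see \cite{HLP}), this is the Euler characteristic of the coarse space of the inertia stack. Each point is therefore weighted by the number of conjugacy classes in its stabilizer. The interior contributes $\chi(U)$, by the classical McKay correspondence. The smooth part of the boundary is a union of copies of $\Gm$ with constant weight, so it contributes zero. The node $q$ contributes $|G_q|$.
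\end{proof}

\subsection{Polygons and the $K$-order}
Let $U^{\mathrm{trop}}$ be the integral affine plane, singular at the origin, which is associated to $(Y,D)$ in \cite{GHK1}. It has one cone for each node of $D$, and corner blow-ups only subdivide it. Its nonzero lattice points are the multiples of the divisorial valuations along which $\Omega$ has a pole. The form $\Omega$ spans the space of logarithmic $2$-forms on $U$, so $U^{\mathrm{trop}}$ depends only on $\cU$.

A component of $\cD$ with generic stabilizer $\mu_r$ determines a lattice point, namely $r$ times its valuation on $X$. We call these points the \emph{vertices} of $\cX$. Their rays cut $U^{\mathrm{trop}}$ into strictly convex cones, one for each node. Near the node $q$ between consecutive vertices $v_1,v_2$, the orbifold is the toric stack of this pair of vectors. In particular $|G_q|=|\det(v_1,v_2)|$.

An orbifold is determined by its coarse space and its stabilizers in codimension one \cite{GS}. So $\cU$ and the vertices determine $\cX$. Conversely, take finitely many lattice points on distinct rays which cut $U^{\mathrm{trop}}$ into strictly convex cones. They are the vertices of a compactification of $\cU$. To construct it, extract the rays by corner blow-ups, contract the chains between them, and take the toric stack structure along the boundary. The contraction is projective because the resulting singularities are rational.

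Let $\psi$ be the function on $U^{\mathrm{trop}}$ which is linear on each cone and equals $1$ at the vertices. It records the order of vanishing of $\cD$. The \emph{polygon} of $\cX$ is $P=\{\psi\le1\}$. It is star-shaped but need not be convex, and its normalized area is $\sum_q|G_q|$. Computing canonical divisors with $\Omega$, we find for two compactifications of $\cU$ that
\begin{equation}\label{eq:K}
K_{\cX'}\le K_\cX\iff\psi\le\psi'\iff P'\subset P .
\end{equation}

\begin{defn}
A \emph{move} is one of the following changes to the set of vertices, provided that the new polygon contains the old one.
\begin{enumerate}[label=(\Roman*)]
\item Add a vertex in the interior of a cone.
\item Move a vertex outwards along its ray, when there are at least two vertices.
\item Delete a vertex whose two adjacent cones form a strictly convex cone.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:moves}
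If $P'\subset P$, then $\cX$ is obtained from $\cX'$ by finitely many moves.
\end{lemma}
\begin{proof}
By piecewise linearity, $P'\subset P$ holds if and only if the vertices of $P'$ lie in $P$ and no vertex of $P$ is interior to $P'$. Using (I), make every lattice point of $\partial P'$ a vertex. Then every vertex of $P$ which lies in $P'$ is a vertex of $P'$.

Suppose that $P\setminus P'$ contains lattice points. We call all of them \emph{candidates}, except that when $P'$ has only one vertex we exclude those on its ray. A candidate exists in that case too. A vertex of $P$ off the ray is one. If $P$ has no such vertex, then its single vertex is not primitive, and an interior lattice point of its edge is one.

Choose a candidate $v$ with $\psi'(v)$ minimal. Make it a vertex by (I) or (II), obtaining $P''\supset P'$. We claim that $P''\subset P$. If not, some vertex $u$ of $P$ is interior to $P''$. Then $\psi'(u)<\psi'(v)$. Also $u$ is not on an excluded ray, since $\psi''=\psi'$ there. By minimality $u\in P'$, so $u$ is a vertex of $P'$. It must be the vertex which was moved out to $v$. But then $\psi(v)>\psi(u)=1$, contrary to $v\in P$.

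Repeating these steps, we may assume that $P\setminus P'$ contains no lattice points and that every vertex of $P$ is a vertex of $P'$. Among the other vertices of $P'$, choose $u$ with $\psi(u)$ minimal. Its neighbours $u_\pm$ lie in the same closed cone of $P$, and $\psi(u_\pm)\ge\psi(u)$. Write $u=\lambda_-u_-+\lambda_+u_+$ with $\lambda_\pm>0$. Applying $\psi$ gives $\lambda_-+\lambda_+\le1$. So deleting $u$ is a move of type (III), and the new polygon still lies in $P$. Continue until only the vertices of $P$ remain.
\end{proof}

\subsection{Semiorthogonal decompositions}
We need the surface case of Kawamata's results on toroidal birational maps. See \cite[Theorem 4.2]{Kaw1} for full faithfulness, and \cite{Kaw2} and \cite[Section 3]{Kaw3} for the complement.

\begin{thm}[Kawamata]\label{thm:Kaw}
Let $\cX$ be obtained from $\cX'$ by one move. The pull-push functor $\Phi:D^b(\cX')\to D^b(\cX)$ through the normalized graph is fully faithful and commutes with restriction to $\cU$. There is a semiorthogonal decomposition
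\[D^b(\cX)=\langle\iota_*B_1,\dots,\iota_*B_\ell,\Phi D^b(\cX')\rangle,\qquad\ell\ge0,\]
in which the $\iota_*B_k$ are exceptional. For (I) and (II), each $B_k$ is a line bundle on the new or modified component of $\cD$. For (III), it is a skyscraper sheaf of length one at the new node.
\end{thm}

We indicate how to read off this form of the statement. For (II), the complement consists of copies of the derived category of an orbifold $\mathbb P^1$, embedded by pullback to the component and a twist. Each copy has a full exceptional collection of line bundles \cite{GL}.

For (I) and (III), the statement is \'etale local at one node, so an irreducible boundary is allowed. Write $a_0v=a_1v_1+a_2v_2$, with coprime positive coefficients, for the vertex which is added or deleted. Locally, both surfaces are open in $[\C^3_{x,y,z}/H]$, where $H$ is diagonalizable and its identity component $\Gm$ has weights $(a_1,a_2,-a_0)$. The image of $\Phi$ is generated by the characters of $H$ whose weight lies in an interval of length $\min(a_0,a_1+a_2)$. The $B_k$ are the twists of $\cO_{z=0}$ for (I), or of $\cO_{x=y=0}$ for (III), by the characters whose weight lies in an adjacent interval of length $|a_1+a_2-a_0|$.

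None of the $B_k$ is perfect on $\cD$. At some node, each is a twist of the structure sheaf of one branch or of the node itself.

\begin{cor}\label{cor:chain}
Let $\cX^\flat$ be the compactification of $U$ with the same vertices as $\cX$. It is obtained from $Y$ by moves, and there is an equivalence $D^b(\cX^\flat)\simeq D^b(\cX)$ which is the identity away from the interior orbifold points. The composite $\Phi:D^b(Y)\to D^b(\cX)$ is fully faithful, and $D^b(\cX)$ has a full exceptional collection.
\end{cor}
\begin{proof}
In each cone of $\cX$, the polygon of the minimal resolution is bounded by the convex hull of the nonzero lattice points. So it lies in $P$, and Lemma \ref{lem:moves} applies. The equivalence is the McKay correspondence \cite{KV} at the interior orbifold points. The rest follows from Theorem \ref{thm:Kaw}, since the rational surface $Y$ has a full exceptional collection.
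\end{proof}

\section{The mirror Lefschetz fibrations and their classification}\label{sec:class}

\subsection{The construction}

\begin{thm}[Lekili--Polishchuk \cite{LP2}, Habermann \cite{Hab}]\label{thm:Hab}
Let $\cD$ be the boundary of a log Calabi--Yau orbifold surface. There is a graded surface $\Sigma$ with $\chi(\Sigma)=-\sum_q|G_q|$ and an equivalence $\varphi:D^b(\cD)\simeq\cW(\Sigma)$.
\end{thm}

By Lemma \ref{lem:local}, $\cD$ is a cycle of the kind treated in \cite[Theorems 2 and 3]{Hab}. The surface is glued from one annulus for each character of the generic stabilizer of each component, and one strip for each character of each $G_q$. This gives its Euler characteristic. It is connected, because $G_q$ contains the product of the two adjacent generic stabilizers, so any two annuli for adjacent branches are joined by a strip.

The $\Ext$ groups in $D^b(\cD)$ are finite-dimensional and vanish in very negative degrees. So for \emph{any} equivalence $\varphi:D^b(\cD)\simeq\cW(\Sigma)$, all $\nu_c$ are positive, and no split closure is needed (Remark \ref{rem:split}). Closed curves have finite-dimensional morphism spaces to all objects, so they correspond to perfect complexes.

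For $E,F\in D^b(\cX)$, the resolution $\omega_\cX\to\cO_\cX$ of $\cO_\cD$ and Serre duality give a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\Ext^{2-i}_\cX(F,E)^\vee\to\Ext^i_\cX(E,F)\to\Ext^i_\cD(\iota^*E,\iota^*F)\to\Ext^{1-i}_\cX(F,E)^\vee\to\cdots.
\end{equation}
In particular, the restriction of an exceptional object is spherical.

\begin{constr}\label{constr}
Let $\cE=(E_1,\dots,E_m)$ be a full exceptional collection on $\cX$. Choose a graded surface $\Sigma$ and an equivalence $\varphi:D^b(\cD)\simeq\cW(\Sigma)$. By Lemma \ref{lem:sph}, $\varphi\iota^*E_j$ is a homologically nontrivial graded simple closed curve $V_j$ with a rank one local system $\xi_j$. Let $w_\cE:W\to\C$ be the Lefschetz fibration with data $(\Sigma;V_1,\dots,V_m)$. Let $b\in H^2(W;\C^\times)$ be the class of $(\xi_j)$.
\end{constr}

\begin{prop}\label{prop:exist}
The triple $(W,w_\cE,b)$ is a mirror of $(\cX,\cD)$, and every mirror arises in this way. The fibration $w_\cE$ does not depend on the choice of $(\Sigma,\varphi)$.
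\end{prop}
\begin{proof}
Take a directed, strictly unital model of the full subcategory on the $E_j$. A strictly unital model of $\varphi\iota^*$ maps it to the directed category $\cA$. By \eqref{eq:les}, this functor is a quasi-isomorphism. Passing to twisted complexes gives an equivalence $D^b(\cX)\simeq\cF(W,w_\cE;b)$ under which $\cap\simeq\varphi\iota^*$.

Conversely, any mirror is recovered by taking $\cE$ to be its collection of thimbles. The last claim is Proposition \ref{prop:geom}.
\end{proof}

\subsection{Recovering the anticanonical divisor}

\begin{prop}\label{prop:divisor}
Let $\cX$ be an orbifold of dimension $d\ge2$, and fix an equivalence $D^b(\cX)\simeq\cF(W,w;b)$. Then $d=2$. There is a unique divisor $\cD$ such that $(\cX,\cD)$ is a log Calabi--Yau orbifold surface and $\cap\simeq\Theta\iota^*$ for a fully faithful functor $\Theta:\Perf(\cD)\to\cW(\Sigma)$.
\end{prop}
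\begin{proof}
Uniqueness is clear, since $\cD$ is the set of points whose skyscraper sheaves are not killed by $\cap$. We prove existence in four steps.

\emph{Step 1: an anticanonical section.} Let $\cA\subset\cB$ be as in Definition \ref{def:FS}. By \cite[Proposition 5.1]{Sei2}, whose proof is unaffected by the local systems, there is a quasi-isomorphism of $\cA$-bimodules $\cB/\cA\simeq\cA^\vee[-1]$. Identify $\cA$-bimodules with kernels on $\cX\times\cX$ \cite{BFN}. The bimodule $\cA^\vee$ gives the Serre functor. Hence $\cB$ is the cone of a morphism
\[s:\Delta_*\omega_\cX[d-2]\longrightarrow\Delta_*\cO_\cX .\]

We claim that $s\ne0$. Otherwise,
\[\Hom^*(\cap E,\cap F)=\Ext^*(E,F)\oplus\Ext^*(E,F\otimes\omega_\cX)[d-1]\]
for all $E$ and $F$. Let $x$ range over the points with trivial stabilizer, and let $C$ be an integral curve containing such a point. Then the objects $\cap\cO_x$ are pairwise orthogonal, and $\Hom^*(\cap\cO_C,\cap\cO_x)\ne0$ if and only if $x\in C$.

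All these objects are finite sums of closed curves with local systems. Label each indecomposable summand by its curve and the eigenvalue of its monodromy. By (W2), two such objects fail to be orthogonal exactly when they share a label or have curves which cross. So each label belongs to at most one $\cap\cO_x$. Therefore, for all but finitely many $x\in C$, a curve of $\cap\cO_x$ crosses a curve of $\cap\cO_C$.

Call the finite set of curves underlying $\cap\cO_x$ the \emph{shape} of $x$. There are countably many shapes, and $C$ is uncountable. So some shape which crosses $\cap\cO_C$ occurs for infinitely many $x$. Every point of that shape lies on $C$, so $C$ is the Zariski closure of the set of these points. It follows that there are only countably many curves $C$, which is false for $d\ge2$. This proves the claim.

There are no negative $\Ext$ groups between sheaves, so $d=2$. On a chart $[V/G]$, the sheaf $\Delta_*\cO_\cX$ is the sum of the structure sheaves of the graphs of the elements of $G$. These graphs are distinct, since the generic stabilizer is trivial, so there are no maps between different summands. Hence $s$ comes from a nonzero section of $\omega_\cX^{-1}$. Let $\cD$ be its zero divisor.

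\emph{Step 2: the functor $\Theta$.} The category $\cB$ is an algebra object in $\QCoh(\cX\times\cX)$ under convolution. As an object under the unit, it is $\Delta_*\cO_\cD$. For $k\ge1$, its $k$-th convolution power is $\Delta_*(\cO_\cD^{\otimes^Lk})$. This complex lies in degrees $\le0$, and its zeroth cohomology is $\Delta_*\cO_\cD$.

The spaces of maps from all convolution powers to $\Delta_*\cO_\cD$ are therefore discrete. So an algebra structure is determined by its binary product, and that product is forced by the unit axiom. Thus $\cB$ is the monad $\iota_*\iota^*$. Its category of modules is $\QCoh(\cD)$, and the free module functor is $\iota^*$. Passing to compact objects, and using Remark \ref{rem:split}, gives $\Theta$.

\emph{Step 3: the Picard group of the boundary.} Since $D^b(\cX)$ has a full exceptional collection, its Hochschild homology lies in degree zero. It contains $H^*(\cO_\cX)$ as a summand, so $H^1(\cO_\cX)=H^2(\cO_\cX)=0$. By \eqref{eq:les}, $h^0(\cO_\cD)=h^1(\cO_\cD)=1$.

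Let $\bar D$ be the coarse space of $\cD$. Pullback $\Perf(\bar D)\to\Perf(\cD)$ is fully faithful. So $J=\Pic^0(\bar D)$ is a smooth connected group of dimension one, and its points are spherical objects. Apply Lemma \ref{lem:family} to a Poincar\'e bundle. We obtain a morphism $J\to\Gm$, which is injective because $\Theta$ is fully faithful. An elliptic curve and the affine line have no nonconstant maps to $\Gm$, so $J\cong\Gm$. By the exponential sequence, the first Betti number of $\bar D$ is $1$.

\emph{Step 4: the divisor is nodal.} Let $\Omega$ be the rational $2$-form $s^{-1}$, and let $f:Y\to X$ be the minimal resolution of the coarse space. Along a prime divisor with generic stabilizer $\mu_r$, the pole orders $k$ of $\Omega$ on $X$ and $k'$ on $\cX$ satisfy
\begin{equation}\label{eq:pole}
k'-1=r(k-1).
\end{equation}
As $k'\ge0$, the divisor $-\operatorname{div}_X\Omega$ is effective, and its support is that of $\bar D$.

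Put $D=-\operatorname{div}_Y\Omega$. The divisor $K_Y$ is $f$-nef. By the negativity lemma \cite[Lemma 3.39]{KM}, $D$ is effective and its support is a union of fibers of $f$. Quotient singularities are rational, so $H^1(\cO_Y)=0$, and hence $D$ is connected. Its support is therefore $f^{-1}(\bar D)$. The nontrivial fibers of $f$ are trees of smooth rational curves, so $b_1(D)=b_1(\bar D)=1$.

For a divisor $0<C<D$, the group $H^1(\cO_C)$ embeds in
\[H^2(Y,\cO_Y(-C))=H^0(Y,\cO_Y(C-D))^\vee=0 .\]
The exponential sequence then gives $b_1(C)=0$. Hence $D$ is reduced, and it has arithmetic genus one.

Let $g$ be the total genus of the normalization of $D$, and let $n$ be the number of components. At a singular point $p$, let $m_p$ be the number of branches and $\delta_p$ the delta invariant. Put $t=\sum_p(m_p-1)-n+1\ge0$. Then
\[1=b_1(D)=2g+t,\qquad 1=p_a(D)=g+t+\sum_p(\delta_p-m_p+1).\]
So $g=0$, $t=1$, and $\delta_p=m_p-1$ for all $p$. A planar singularity with this property is a node.

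Thus $(Y,D)$ is log canonical: $\Omega$ has at most a simple pole along every divisor over $Y$. By \eqref{eq:pole}, with $r$ the ramification index, the same holds over every chart of $\cX$. An integral log canonical boundary on a smooth surface is reduced and nodal. Finally, $\cD$ has a node, since otherwise $\bar D$ would be a smooth curve and $b_1(\bar D)$ would be even.
\end{proof}

\subsection{Recovering the fiber}

\begin{prop}\label{prop:fiber}
In the situation of Proposition \ref{prop:divisor}, the vanishing cycles fill a connected subsurface $N\subset\Sigma$ as in (W3). The functor $\Theta$ extends to an equivalence $D^b(\cD)\simeq\cW(N)$.
\end{prop}
\begin{proof}
Let $E_j\in D^b(\cX)$ correspond to the thimbles, so that $\Theta\iota^*E_j=V_j$. The $\iota^*E_j$ split-generate $\Perf(\cD)$, because $\iota_*$ is conservative.

The category $D^b(\cX)$ is indecomposable: vector bundles generate it, and each of them maps nontrivially to a general skyscraper sheaf. By (W2), the union of the $V_j$ is therefore connected. If they were all the same curve, their local systems would also agree. They would then generate only one spherical object up to shift, contrary to Step 3 above. So (W3) applies, and we regard $\Theta$ as a functor to $\cW(N)$.

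For $Z\in\cW(N)$, the module $\hom(\Theta(-),Z)$ over $\Perf(\cD)$ is an object $RZ\in\QCoh(\cD)$. The spaces $\Hom^*(E_j,\iota_*RZ)=\Hom^*(V_j,Z)$ are finite-dimensional. Hence $\iota_*RZ$, and so $RZ$, is bounded and coherent. We obtain a functor
\[R:\cW(N)\to D^b(\cD),\qquad R\Theta\simeq\mathrm{id},\]
which induces isomorphisms $\Hom^*(\Theta F,Z)\cong\Hom^*(F,RZ)$ for perfect $F$. We show that $R$ is an equivalence.

\emph{Step 1: approximation by closed curves.} Fix an arc $Z$. Truncating a locally free resolution of $RZ$ gives, for each $k$, a perfect complex $F_k$ and a map $F_k\to RZ$ whose cone lies in degrees $\le-k$. The corresponding map in $\cW(N)$ extends to a triangle
\begin{equation}\label{eq:approx}
\Theta F_k\longrightarrow Z\longrightarrow Z_k,
\end{equation}
and $RZ_k$ is that cone. Below, $C$ denotes constants independent of $k$. We have $\Hom^i(V_j,Z_k)=0$ for $i>C-k$.

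Write $Z_k=Z_k'\oplus Z_k''$, where $Z_k''$ collects the peripheral summands. By Lemma \ref{lem:phase}, the phase of every summand of $Z_k'$ is everywhere at most $C-k$.

\emph{Step 2: all $\nu_c$ are positive.} Suppose that $\nu_c\le0$, and take $Z$ with both ends in the cusp $c$. By (W2), every generator of $\Hom^*(Z,Z_k')$ has degree at most $C-k$. For large $k$, the map $Z\to Z_k'$ therefore vanishes. Then the fiber of $Z\to Z_k''$ is a summand of $\Theta F_k$. So $Z$ lies in the triangulated category of closed curves, which is impossible because $\End^*(Z)$ is infinite-dimensional.

It follows that peripheral curves have no gradings, so $Z_k''=0$. It also follows that $\cW(N)$ is split-closed.

\emph{Step 3: $R$ is fully faithful.} Let $A$ be a second arc. By (W2) and Step 2, $\Hom^i(Z_k,A)=0$ for $i<k-C$. Also $\Hom^i(RZ_k,RA)=0$ for $i<k-C$. For fixed $i$ and large $k$, the triangle \eqref{eq:approx} thus gives
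\[\Hom^i(Z,A)\cong\Hom^i(\Theta F_k,A)\cong\Hom^i(F_k,RA)\cong\Hom^i(RZ,RA).\]
The composite is the map induced by $R$. Since arcs generate, $R$ is fully faithful.

\emph{Step 4: $R$ is essentially surjective.} Its image is a thick subcategory containing $\Perf(\cD)$. The split closure of $D^b(\cD)/\Perf(\cD)$ depends only on the formal neighbourhoods of the nodes \cite{Orl}. It is the sum over $q$ of the $G_q$-equivariant singularity categories of $\C[[x,y]]/(xy)$. Without the group, this is the category of finite-dimensional $\Z/2$-graded vector spaces. So the sum is semisimple.

Suppose that $R$ is not essentially surjective. Then some simple object $S$ of this sum is orthogonal to the image of $R$. Choose $F\in D^b(\cD)$ representing $S\oplus S[1]$. Since $\cD$ is Gorenstein, $\Ext$ groups of large degree are computed in the singularity category. Hence $\Hom^*(RZ,F)$ is finite-dimensional for every $Z$.

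A finite-dimensional module over a smooth category is perfect. So $\hom(R(-),F)$ is represented by an object $Z_0\in\cW(N)$. The cone of $RZ_0\to F$ is right orthogonal to $\Perf(\cD)$, and hence is zero. Thus $F$ is in the image of $R$, contradicting the choice of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Corollary \ref{cor:chain} and Proposition \ref{prop:exist} show that (b) implies (a), and that every $\cD$ occurs with every full exceptional collection. Proposition \ref{prop:divisor} shows that (a) implies (b), and that $\cD$ is unique. By (W3), shrinking the fiber to $N$ does not change the directed category. The result is a mirror of $(\cX,\cD)$ by Proposition \ref{prop:fiber}. By Proposition \ref{prop:exist}, its fibration is $w_\cE$, where $\cE$ is the collection of thimbles.
\end{proof}

\section{Stabilization and the mirror map}\label{sec:stab}

\subsection{A criterion for destabilization}

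\begin{prop}\label{prop:stab}
Let $(\cX',\cD')$ and $(\cX,\cD)$ be log Calabi--Yau orbifold surfaces whose interiors have the same minimal resolution. Let $\Phi:D^b(\cX')\to D^b(\cX)$ be fully faithful. Assume that:
\begin{itemize}
\item $\iota^*\Phi\cO_x=0$ for every point $x\in\cX'\setminus\cD'$ with trivial stabilizer;
\item $D^b(\cX)=\langle\iota_*B_1,\dots,\iota_*B_\ell,\Phi D^b(\cX')\rangle$, where the $\iota_*B_k$ are exceptional and no $B_k\in D^b(\cD)$ is perfect.
\end{itemize}
Let $\cE'$ be a full exceptional collection on $\cX'$. Put $\cE=(\iota_*B_1,\dots,\iota_*B_\ell,\Phi\cE')$, and let $(W,w_\cE,b)$ be any mirror given by Construction \ref{constr}. Then $w_\cE$ is obtained from $w_{\cE'}$ by $\ell$ stabilizations. The triple $(W,w_{\cE'},b)$ is a mirror of $(\cX',\cD')$, and stabilization induces the functor $\Phi$.
\end{prop}
\begin{proof}
Write the vanishing cycles of $w_\cE$ as $L_1,\dots,L_\ell,V_1,\dots,V_m\subset\Sigma$.

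\emph{Finding the arcs.} The object $B_k$ is indecomposable, because $\iota_*B_k$ is. It is not perfect, so $\varphi B_k$ is an arc $A_k$. We have $\Hom^*_\cD(\iota^*E,B_k)=\Hom^*_\cX(E,\iota_*B_k)$. By semiorthogonality and (W2), $A_k$ crosses $L_k$ exactly once and misses all later vanishing cycles.

We destabilize in the order $k=1,\dots,\ell$. Suppose that we have cut $\Sigma$ along $k-1$ arcs which miss $L_k$ and all later cycles. These cuts divide $A_k$ into pieces. Keep the piece which meets $L_k$. At each of its self-crossings in turn, choose the smoothing which keeps it connected. We obtain a properly embedded arc in the cut surface, which meets $L_k$ once and misses the later cycles.

Cutting along this arc and discarding $L_k$ is a destabilization. The surface stays connected, because $L_k$ joins the two sides of the cut. After $\ell$ steps we reach a fibration $(\Sigma';V_1,\dots,V_m)$ with $\chi(\Sigma')=\chi(\Sigma)+\ell$.

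\emph{Identifying the result.} The directed category of the $V_j$, with their local systems, generates $\Phi D^b(\cX')\simeq D^b(\cX')$. Its functor to $\cW(\Sigma)$ is $\varphi\iota^*\Phi$. Let $N\subset\Sigma'$ be the subsurface filled by the $V_j$. By Theorem \ref{thm:class}, $(N;V_1,\dots,V_m)$ is a mirror of $(\cX',\cD'')$ for some $\cD''$.

The first hypothesis gives $\cD''\subset\cD'$. Both divisors are reduced and anticanonical, so $\cD''=\cD'$. Thus $(N;V_1,\dots,V_m)$ is $w_{\cE'}$.

It remains to show that $\Sigma'\setminus N$ is a collar. Let $q'$ run over the nodes of $\cD'$. By Lemma \ref{lem:count},
\begin{equation}\label{eq:number}
\ell=\sum_q|G_q|-\sum_{q'}|G_{q'}| .
\end{equation}
Theorem \ref{thm:Hab} and Proposition \ref{prop:geom} now give $\chi(\Sigma')=\chi(N)$. No component of $\Sigma'\setminus N$ is a disc, so all of them are annuli. An annulus joining two boundary components $c,c'$ of $N$ would give $\nu_c+\nu_{c'}=0$, whereas both numbers are positive. So every annulus is a collar.

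The local systems on the $V_j$ have not changed. Hence the B-field of the destabilized fibration is the restriction of $b$, and the inclusion of directed categories is $\Phi$.
\end{proof}

\subsection{Stabilization and the $K$-order}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Assume (a), and fix a full exceptional collection on $\cX'$. By \eqref{eq:K} and Lemma \ref{lem:moves}, there is a chain of moves from $\cX'$ to $\cX$. Extend the collection along this chain by Theorem \ref{thm:Kaw}, and apply Construction \ref{constr} to $\cX$. Then apply Proposition \ref{prop:stab} to each move, going from $\cX$ back to $\cX'$. This proves (b). By \eqref{eq:number}, the number of stabilizations is the normalized area of $P\setminus P'$. It is zero if $K_{\cX'}=K_\cX$.

For the converse we adapt an argument of Kawamata \cite[Section 2]{Kaw3}. Assume (b), and let $\Phi$ be the induced embedding. The inclusion of the fibers gives a functor $\Psi:\Perf(\cD')\to\Perf(\cD)$ with $\Psi\iota'^*\simeq\iota^*\Phi$. Extend these functors to quasicoherent sheaves. By adjunction we get a natural transformation $\Phi\iota'_*\iota'^*\to\iota_*\iota^*\Phi$, compatible with the unit maps from $\Phi$.

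Let $\cK\in D^b(\cX'\times\cX)$ be the kernel of $\Phi$. Taking the fibers of the unit maps gives a morphism
\[\cK\otimes\cO(-\cD'\times\cX)\longrightarrow\cK\otimes\cO(-\cX'\times\cD)\]
which commutes with the natural maps to $\cK$.

Since $\Phi$ commutes with restriction to $\cU$, the restriction of $\cK$ to $\cX'\times\cU$ is the structure sheaf of the graph. Choose a smooth projective surface $Z$ with generically finite maps $p':Z\to\cX'$ and $p:Z\to\cX$ which agree over $\cU$. The double dual of the ordinary pullback of $\mathcal H^0(\cK)$ to $Z$ is a line bundle $\cL$. The morphism above shows that $\cL(-p'^*\cD')\subset\cL(-p^*\cD)$ as subsheaves of $\cL$. Hence $p^*\cD\le p'^*\cD'$, which is (a).
\end{proof}

\subsection{The mirror map}\label{sec:map}
Let $(Y,D)$ be a smooth pair, and let $D_1,\dots,D_n$ be the components of $D$. Write $Y$ as an iterated blow-up of a minimal rational surface. Let $\cL_1,\dots,\cL_m$ be the full exceptional collection of line bundles which \cite[Section 2.3]{HK} attaches to this presentation.

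Let $T_n$ be the torus with $n$ boundary components. It has a longitude $V_0$, and meridians $M_1,\dots,M_n$ between consecutive boundary components. The \emph{Hacking--Keating fibration} $w_Y:W\to\C$ has fiber $T_n$ and vanishing cycles
\[V_j=\prod_i\tau_{M_i}^{\cL_j\cdot D_i}(V_0),\]
where $\tau$ denotes the Dehn twist.

Let $D^\perp\subset\Pic(Y)$ consist of the line bundles of degree zero on every $D_i$. An orientation of the cycle $D$ identifies $\Pic^0(D)$ with $\C^\times$. The \emph{period point} is the restriction map $\phi:D^\perp\to\Pic^0(D)=\C^\times$, and the pair is \emph{distinguished} if $\phi$ is trivial \cite{GHK2}.

We can deform $(Y,D)$, together with its presentation as a blow-up, to a distinguished pair. To do so, specialize $\mathbb F_0$ to $\mathbb F_2$ if necessary, and slide along the boundary those centers which are smooth points of it. The numbers $\cL_j\cdot D_i$ do not change. So $w_Y$ is the fibration which \cite{HK} attaches to the distinguished pair.

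The classes of $V_0,M_1,\dots,M_n$ form a basis of $H_1(T_n)$. With suitable orientations, $[V_j]=[V_0]+\sum_i(\cL_j\cdot D_i)[M_i]$. Therefore
\[H_2(W)=\Big\{(a_j)\in\Z^m:\ \sum_ja_j=0,\quad\sum_ja_j\,\cL_j\cdot D_i=0\text{ for all }i\Big\}.\]
The map $(a_j)\mapsto\bigotimes_j\cL_j^{a_j}$ is a surjection $H_2(W)\to D^\perp$. Composing it with $\phi$, we regard the period point as a class in $\Hom(H_2(W),\C^\times)=H^2(W;\C^\times)$.

\begin{prop}\label{prop:map}
Apply Construction \ref{constr} to $(Y,D)$ and $(\cL_1,\dots,\cL_m)$, with any choice of $(\Sigma,\varphi)$. The resulting fibration is $w_Y$, and the B-field is the period point for one of the two orientations of $D$.
\end{prop}
\begin{proof}
Choose a smooth point $p_i$ of $D$ on each $D_i$. The equivalence $D^b(D)\simeq\cW(T_n)$ of \cite{LP1} sends $\cO_D$ and $\cO_{p_i}$ to objects supported on $V_0$ and $M_i$. By Proposition \ref{prop:geom}, we may identify $\Sigma$ with $T_n$ so that $\varphi$ does the same. Tensoring with a local system on $T_n$ does not change $b$. So we may assume that these $n+1$ objects have trivial local systems.

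By Lemma \ref{lem:family}, $\varphi$ sends each $L\in\Pic^0(D)$ to $V_0$ with some holonomy $h(L)$, where $h:\Pic^0(D)\to\Gm$ is a morphism. It is injective and $h(\cO_D)=1$. Hence $h$ is one of the two group isomorphisms, and it determines an orientation of $D$.

The spherical twist in $\cO_{p_i}$ is the tensor product with $\cO_D(p_i)$. Under $\varphi$ it acts on curves with local systems as $\tau_{M_i}$ \cite[Section 17j]{Sei1}. Thus $\varphi(\cL_j|_D)$ is the curve $V_j$, with holonomy
\[h\Big(\cL_j|_D\otimes\cO_D\big(-\textstyle\sum_i(\cL_j\cdot D_i)\,p_i\big)\Big).\]
When we evaluate $b$ on $(a_j)\in H_2(W)$, the multiples of the $p_i$ cancel. The value is $h(\bigotimes_j\cL_j^{a_j}|_D)$, as claimed.
\end{proof}

\subsection{The proof of homological mirror symmetry}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Extend $(\cL_1,\dots,\cL_m)$ to a full exceptional collection $\cE$ on $\cX$, along the chain of functors in Corollary \ref{cor:chain}. Put $w_\cX=w_\cE$. With the B-field of Construction \ref{constr}, this is a mirror of $(\cX,\cD)$.

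Apply Proposition \ref{prop:stab} first to the McKay equivalence, with $\ell=0$, and then to each move. This destabilizes $w_\cX$ to a mirror of $(Y,D)$ whose thimbles correspond to the $\cL_j$, and it gives the commutative diagram. Proposition \ref{prop:map} identifies that mirror with $w_Y$ and the B-field with the period point. This proves the first two bullets.

For the third, the case $\ell=0$ lets us replace $\cX$ by $\cX^\flat$. We may take the deformation $(Y_t,D)$ of Section \ref{sec:map} one smooth base curve at a time. Let $\cX_t$ be the compactification of $Y_t\setminus D$ with the same vertices as $\cX$. The moves, their kernels and the sheaves $B_k$ are defined by toroidal data, so they exist in the family. Hence the members of the collections $\cE_t$ are the fibers of perfect complexes.

The boundaries $\cD_t$ form a locally trivial deformation. The sheaf of vector fields on $\cD_t$ is the pushforward of the structure sheaf of its normalization, and its $H^1$ vanishes. So the family of boundaries is trivial \'etale locally on the base. By Lemma \ref{lem:family}, the vanishing cycles are constant in any such trivialization. By Proposition \ref{prop:exist}, the fibration does not depend on the trivialization. It is therefore constant along the deformation.
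\end{proof}

\begin{rem}
Suppose that the orbifold points are isolated and lie at nodes of $\cD$, as in \cite{Sim}. The exceptional sheaves of Ishii and Ueda \cite{IU} are then pushed forward from twists of the modules $\C[x,y]/(x,y^j)$, which are not perfect on $\cD$. So Proposition \ref{prop:stab} applies to their functor as well, and the proof above works with their collection. The vanishing cycles for this collection are the ones computed in \cite{Sim}. In this way Theorem \ref{thm:main} recovers \cite[Theorem 0.1]{Sim} and extends it, with the same fibration and the same functor, to every complex structure.
\end{rem}

\appendix
\section{Curves on graded surfaces}

\subsection{A bound on phases}

\begin{lemma}\label{lem:phase}
Let $V_1,\dots,V_m$ be graded closed geodesics with local systems, which cut a graded surface into polygons and once-punctured polygons. There is a constant $C$ with the following property. Let $Z$ be a nonperipheral indecomposable object with $\Hom^i(V_j,Z)=0$ for all $j$ and all $i>k$. Then the phase of $Z$ is everywhere at most $k+C$.
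\end{lemma}
\begin{proof}
By (W2), the bound holds at every point where $Z$ crosses some $V_j$. No complete geodesic is contained in one of the closed polygons. So these crossings cut $Z$ into compact segments and rays running into cusps, each contained in one polygon. Along a geodesic segment in a compact polygon, the variation of the phase is uniformly bounded.

Lift a once-punctured polygon to the upper half-plane, with the cusp at infinity. On the lift, the angle of the line field is a linear function of $x$ plus a bounded function. Along a geodesic, $x$ is monotone and the Euclidean tangent direction turns by less than $\pi$. So the phase along a segment is a monotone function plus a uniformly bounded one. It therefore exceeds the larger of its two endpoint values by at most a constant. A ray into the cusp is vertical, so the variation of the phase along it is also uniformly bounded.
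\end{proof}

\subsection{Equivalences are geometric}

\begin{proof}[Proof of Proposition \ref{prop:geom}]
Arcs are the indecomposable objects with infinite-dimensional endomorphism algebra. So $\Xi$ induces a bijection on arcs. Call a nonzero homogeneous morphism of arcs $f:A\to A'$ \emph{torsion} if $f\circ\End^*(A)$ is finite-dimensional. If $A$ and $A'$ are embedded, and are equal or disjoint, there are no torsion morphisms, because chords compose by concatenation.

On the other hand, every crossing $f$ is torsion, including a self-crossing. To see this, represent $f$ by crossing lifts $\tilde A,\tilde A'$. All but finitely many generators of $\End^*(A)$ are chords, represented by lifts of $A$ which share an endpoint with $\tilde A$. Place that endpoint at infinity. These lifts are then a discrete family of vertical lines, while $\tilde A'$ is a semicircle. Only finitely many of the lines meet the closure of the semicircle. So only finitely many of the compositions with $f$ can be nonzero.

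It follows that $\Xi$ and its inverse preserve embeddedness and disjointness. Hence $\Xi$ takes an ideal triangulation $\{A_k\}$ of $\Sigma$ to an ideal triangulation $\{A_k'\}$ of $\Sigma'$.

We next show that the two triangulations have the same labelled ribbon graph. Let $\sigma$ send an end of an arc to the next end around its cusp, and let $\epsilon$ exchange the two ends of each arc. The \emph{word} of an end $e$ is the sequence of labels of the arcs containing $e,\sigma e,\sigma^2e,\dots$.

Consider the graded algebra $\bigoplus_{k,l}\Hom^*(A_k,A_l)$. The span of its homogeneous noninvertible morphisms is the span of the chords. The chords starting on $A_k$ form a module, which is the direct sum of two indecomposable graded modules, one for each end. Their successive radical layers are simple, and they spell out the two words after the initial letter $k$. By the Krull--Schmidt theorem, $\Xi$ preserves the multiset of words.

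If the words are distinct, they determine the ribbon graph. Indeed, $\sigma$ deletes the first letter, and $\epsilon$ exchanges the two words with a given first letter.

Otherwise, some $e$ and $\epsilon e$ have the same word. Then $\sigma^i\epsilon e=\epsilon\sigma^ie$ for all $i$, and by connectedness $\sigma$ commutes with $\epsilon$. Since $\epsilon^2=(\sigma\epsilon)^3=1$, there are six ends and $\sigma$ permutes them cyclically. The surface is a once-punctured torus. The words give the cyclic order of the three arcs, and this again determines the ribbon graph.

So there is an orientation-preserving diffeomorphism taking each $A_k$ to $A_k'$. A spherical object $Z$ is a simple closed curve, and it is not peripheral since all $\nu_c>0$. Such a curve is determined up to isotopy by its geometric intersection numbers with an ideal triangulation. These numbers are $\dim\Hom^*(Z,A_k)$, which $\Xi$ preserves.
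\end{proof}

\end{document}
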